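\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\BB{\mathbb{B}}
\newcommand\cO{\mathcal{O}}
\newcommand\epsi{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}

\title{A smoothability criterion for Gorenstein Fano toric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient combinatorial condition on a reflexive polytope of dimension 3 for the associated Fano toric threefold to be smoothable. Every facet must carry a $0$-mutable Laurent polynomial, and the irreducible factors of the polynomials on adjacent facets must satisfy one inequality along the common edge. No assumption is made on the singularities.
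\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be one of the 4319 reflexive polytopes of dimension 3 \cite{KS}, and let $X_P$ be the Gorenstein Fano toric threefold defined by its spanning fan. The affine chart of a facet of $P$ may have no smoothing. It may also happen that the smoothings of two adjacent charts do not fit together along a curve of singularities. The second phenomenon was found by Petracci \cite{Pe}, who proved that $X_P$ is not smoothable if two facets are adjacent almost-flat $A_n$-triangles.

In the opposite direction, Corti--Hacking--Petracci \cite{CHP} smooth $X_P$ when every facet is a Minkowski sum of unit segments and $A_n$-triangles ($n\ge0$) and a matching condition holds along the edges. They show by an example that these hypotheses are not necessary. For a single chart, Corti--Filip--Petracci \cite{CFP} conjectured that smoothings are governed by $0$-mutable Laurent polynomials, and Filip \cite{Fi} constructed formal deformations from such polynomials.

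Here we settle the global question for every $P$. An edge $e$ has a lattice length $\ell_e$ and a \emph{colength} $k_e$, the lattice length of the dual edge. A \emph{$0$-mutable decomposition} of a facet $F$ is a list of curves defined by irreducible $0$-mutable polynomials whose Newton polygons add up to $F$. Each such curve $C$ has a sequence of multiplicities $\nu_{e,1}(C)\ge\nu_{e,2}(C)\ge\cdots$ along each edge $e$. The definitions are in \S\ref{sec:cluster}.

\begin{theorem}\label{thm:main}
Let $P$ be a reflexive polytope of dimension $3$. Then $X_P$ is smoothable if and only if one can choose a $0$-mutable decomposition of every facet so that
\begin{equation}\label{eq:main}
\sum_{a=1}^{\ell_e}\nu_{e,a}(C)\,\nu_{e,\ell_e+1-a}(C')\le 1
\end{equation}
whenever $e=F\cap G$ is an edge of colength $1$, $C$ is a curve in the decomposition of $F$, and $C'$ is a curve in the decomposition of $G$.
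\end{theorem}

Two adjacent $A_n$-triangles are almost-flat exactly when their common edge has colength $1$. The left side of \eqref{eq:main} is then $n+1$, so we recover the theorem of \cite{Pe}. In fact one triangle is enough.

\begin{cor}\label{cor:triangle}
Suppose that a facet $G$ is an $A_n$-triangle, $n\ge1$, whose long edge $e=F\cap G$ has colength $1$. If $X_P$ is smoothable, then $F$ is a Minkowski sum of lattice polytopes each of which contributes at most one unit of length to $e$. In particular, $X_P$ is not smoothable if $F$ is Minkowski indecomposable.
\end{cor}

For the decompositions used in \cite{CHP}, the inequality says that the lengths contributed to $e$ by a summand of $F$ and by a summand of $G$ add up to at most $\ell_e+1$. This follows from their matching condition. The criterion is a finite computation for each $P$; we have not run it on the list of \cite{KS}.

\subsection*{Idea of the proof of Theorem~\ref{thm:main}}
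Given a smoothing, we consider its anticanonical K3 surfaces close to the toric boundary. Each facet $F$ gives a disc of such surfaces, and the vanishing cycles over this disc are roots of a rational surface $Y_F$. Folding the periods into a Weyl chamber gives subharmonic functions, whose masses are the multiplicities in a $0$-mutable decomposition of $F$. Two adjacent facets give a bidisc. Over it, the period must cross the wall of $C$ and the wall of $C'$ at one point. Hence $C\cdot C'\le1$, which is \eqref{eq:main}.

Conversely, we deform each chart using a scattering diagram and its Weyl group symmetry. The inequality allows us to glue these deformations. Periods show that the general fibre is terminal, and Namikawa's theorem \cite{Na} completes the proof.

\subsection*{Relation to Mirror Symmetry}
Deformations of Fano toric varieties are expected to correspond to rigid maximally mutable Laurent polynomials \cite{CKPT}. In that picture $C$ and $C'$ are $(-2)$-curves in the base locus of the mirror pencil of K3 surfaces, and \eqref{eq:main} bounds their intersection number. We do not assume any conjecture.

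Our local families are obtained from the mirror construction of Gross--Hacking--Keel \cite{GHK1}. The use of orbit sums goes back to Looijenga \cite{Lo}, and the idea of setting them equal to polynomials in one variable appears in Nekrasov--Pestun \cite{NP}.

\subsection*{Notation and conventions}
We work over $\CC$. The polytope lies in $N_\RR$, and $M$ is the dual of $N$. We write $X=X_P$, $D$ for the toric boundary, and $U_\tau$ for the chart of a face $\tau$. For a facet $F$, let $x_F$ be the fixed point, $m_F\in M$ the form equal to $1$ on $F$, and $u_F=\chi^{m_F}$. Then $u_F=s_0/s_F$, where $s_0$ and $s_F$ are monomial sections of $-K_X$ and $s_0$ defines $D$.

For an edge $e=F\cap G$, seen from $F$, write $m_F-m_G=k_en_e$ and $w=w_e=\chi^{n_e}$. Then $U_e=\{xy=u_F^{\ell_e}\}\times\CC^*_w$ and $u_G=u_Fw^{-k_e}$. Seen from $G$, the coordinate $w$ is inverted. We put $r_e=k_e\ell_e$.

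\section{Cluster surfaces and $0$-mutable decompositions}\label{sec:cluster}

\begin{setup}\label{setup}
Fix a facet $F$. Put $N_F=m_F^\perp\subset N$ and $\bar M=M/\ZZ m_F$. The images $\bar n_e\in\bar M$ span the rays of the normal fan of $F$. Take a smooth projective toric surface whose fan refines it. For each edge $e$, blow up $r_e$ times the point $-1$ on the successive strict transforms of the boundary component of $\bar n_e$. We obtain a surface $Y_F$ with an anticanonical cycle $B_F$.

Let $E_{e,1},\dots,E_{e,r_e}$ be the total transforms of the exceptional curves, and put $\nu_{e,a}(\beta)=\beta\cdot E_{e,a}$. These numbers identify the lattice $B_F^\perp$ of classes orthogonal to all components of $B_F$ with the lattice of integer vectors satisfying $\sum\nu_{e,a}\bar n_e=0$.
\end{setup}

An \emph{internal curve} will mean a smooth rational curve of square $-2$ on $Y_F$ which is disjoint from $B_F$. Let $W_F$ be the group generated by the reflections in the internal curves. Those of class $E_{e,a}-E_{e,a+1}$ are called \emph{exceptional}. All the others meet the torus.

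\begin{definition}\label{def:decomposition}
A \emph{$0$-mutable curve} of $F$ is an internal curve which is not exceptional. A \emph{$0$-mutable decomposition} of $F$ is a list of $0$-mutable curves, with repetitions allowed, such that $\sum_C\sum_a\nu_{e,a}(C)=\ell_e$ for every edge $e$. Equivalently, the Newton polygons of their equations have Minkowski sum $F$.
\end{definition}

\begin{remark}\label{rmk:explicit}
By \cite[\S3]{CFP} the equations of these curves are $0$-mutable polynomials. This explains the name and is not used below. Choose coordinates in which $C$ has equation $\sum_{h\ge0}f_h(x)y^h$, where $f_0\ne0$ and $h$ is the height above $e$. Then
\[
\nu_{e,1}(C)+\dots+\nu_{e,a}(C)=\min_h\,(ah+\operatorname{ord}_{x=-1}f_h).
\]
Moreover $C^2$ is the normalised area of the Newton polygon minus $\sum\nu_{e,a}(C)^2$. Since $C$ is determined by its class, $F$ has finitely many decompositions.
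\end{remark}

\begin{lemma}\label{lem:weyl}
Let $h$ be an orientation preserving diffeomorphism of $Y_F$ which preserves the positive cone and the class of each component of $B_F$. If $h$ acts on $\Pic Y_F$ with finite order, then it acts as an element of $W_F$.
\end{lemma}

\begin{proof}
Let $\mathrm{Adm}$ be the group of isometries which preserve the boundary classes and the ample cone of a generic deformation of $(Y_F,B_F)$. By Friedman--Morgan \cite{FM}, $h$ acts as an element of $\mathrm{Adm}$; see \cite[Theorem~5.14]{Fr}. Our pair has trivial period point \cite[Lemma~2.8]{GHK2}. So $\mathrm{Adm}/W_F$ is the group of automorphisms of $Y_F$ fixing $B_F$ pointwise; this is \cite[Theorem~5.1]{GHK2}, in the form stated in \cite[\S1.1]{HK}. That group is torsion free, because an automorphism of finite order which fixes two transverse curves pointwise is the identity.
\end{proof}

\section{K3 surfaces near the toric boundary}\label{sec:k3}

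Let $S$ be a K3 surface with Du Val singularities and a polarisation $H$. Homology always refers to the minimal resolution. Let $\gamma\in H^\perp$ be primitive and isotropic, and put $\Lambda=\{\gamma,H\}^\perp/\ZZ\gamma$. This lattice has signature $(1,18)$. By the Hodge index theorem we can normalise the $2$-form by $\int_\gamma\Omega=1$. For $\beta\in\Lambda$ we set
\[
z^\beta=\exp\Bigl(2\pi i\int_\beta\Omega\Bigr),\qquad \omega\cdot\beta=-\log|z^\beta|.
\]
This defines $\omega\in\Lambda_\RR$, and $\omega^2=2\pi^2\int_S\Omega\wedge\bar\Omega>0$. The \emph{positive cone} is the half of $\{x^2>0\}$ containing $\omega$.

\begin{lemma}\label{lem:finite}
If the monodromy of a one-parameter degeneration of polarised K3 surfaces fixes $\gamma$, then it acts on $\Lambda$ with finite order.
\end{lemma}

\begin{proof}
Let $L$ be the logarithm of a unipotent power, and suppose $L\ne0$. Then $L(x)=(x\cdot\mu)\gamma'-(x\cdot\gamma')\mu$, where $\gamma'$ is isotropic, $\mu\cdot\gamma'=0$ and $\mu^2\ge0$. The kernel of $L$ on $H^\perp$ is negative semidefinite. Its radical is $\langle\gamma'\rangle$ if $\mu^2>0$ and $\langle\gamma',\mu\rangle$ if $\mu^2=0$. As $\gamma$ lies in this radical, we may take $\gamma'=\gamma$. Then $L$ is zero on $\Lambda$.
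\end{proof}

\begin{definition}\label{def:standard}
Let $K\subset\CC^n$ be a product of circles. Let $S_{\epsi,c}$ be a family of anticanonical divisors on deformations of $X$, defined for small $\epsi$ and for $c$ near $K$, with $S_{0,c}=D$. It is \emph{standard} if the following hold.
\begin{enumerate}
\item[(S1)] Near each $(x_F,c)$ it is isomorphic, over the $(\epsi,c)$-space, to the family $\{u_F=\epsi\}\subset U_F$.
\item[(S2)] Near the open double curve of each edge $e$ it is $xy=\epsi^{\ell_e}g(w;\epsi,c)$. Here $g(w;0,c)$ is a polynomial of degree $r_e$ with nonzero constant term, and the multiplicities of the roots of $g$ do not depend on $(\epsi,c)$.
\end{enumerate}
\end{definition}

We label the roots on $e$, with multiplicity, as $w_{e,1},\dots,w_{e,r_e}$. The next statement adapts the usual topological description of Type III degenerations to our setting; compare \cite[\S3]{EF} and \cite{Sy}.

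\begin{proposition}\label{prop:topology}
Let $S=S_{\epsi,c}$ be a member of a standard family, with $0<|\epsi|\ll1$. There is a class $\gamma$ as above, and for every facet there is a piece $S_F\subset S$ diffeomorphic to the complement of a neighbourhood of $B_F$ in $Y_F$. This gives an embedding $B_F^\perp=H_2(S_F)/\ZZ\gamma\hookrightarrow\Lambda$, with the following properties.
\begin{enumerate}
\item[(a)] Let $\beta\in B_F^\perp$ and $\beta'\in B_G^\perp$, with $F\ne G$. If $F\cap G$ is an edge $e$, then $\beta\cdot\beta'=\sum\nu_{e,a}(\beta)\nu_{e,a'}(\beta')$, where $a$ and $a'$ are the labels of the same root on the two sides. Otherwise $\beta\cdot\beta'=0$.
\item[(b)] $z^{E_{e,a}-E_{e,b}}$ tends to $w_{e,a}/w_{e,b}$ as $\epsi\to0$.
\item[(c)] $\omega=\lambda\log(1/|\epsi|)+O(1)$, where $\lambda\in\Lambda_\QQ$ and $\lambda^2>0$. The class $\lambda$ is zero on the exceptional curves. Both $\lambda$ and $\omega$ are positive on every $0$-mutable curve.
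\item[(d)] Take a loop in $K$ along which the family is trivial outside $S_F$, and along which each $w_{e,a}$ returns to itself. Let $\mu\in B_F^\perp$ be such that $\nu_{e,a}(\mu)$ is the winding number of $w_{e,a}$. Then $z^\beta$ has winding number $\mu\cdot\beta$, for every $\beta\in\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\rho'$ small and $\rho$ large, so that all roots lie in $\rho'<|w|<\rho$. Let $S_F$ be the part of $S$ near $D\cap U_F$ on which $|w_e|\le\rho$ for all edges $e$ of $F$. By (S1), the part on which all $|w_e|\le\rho'$ is the product of the torus $N_F\otimes S^1$ and a polygon. We call it the central piece, and we let $\gamma$ be the class of this torus. By (S2), $\gamma$ is also the class of $\{|x|=|y|,\ |w|=\text{const}\}$, so it does not depend on $F$. It is the vanishing cycle of a Type III degeneration, hence primitive. The polarisation is trivial on $S_F$, where $s_F\ne0$.

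A multiple root gives a singularity of type $A$, whose resolution is diffeomorphic to the surface obtained by separating the roots. So we may assume that the roots have distinct arguments. Let $\delta_{e,a}$ and $E_{e,a}$ be the discs $\{|x|=|y|\}$ over the radial segments from $w_{e,a}$ to $|w|=\rho'$ and to $|w|=\rho$. Then $S_F$ is obtained from the central piece by attaching one $2$-handle for each root, with core $\delta_{e,a}$ and cocore $E_{e,a}$. The attaching circle is the subgroup of the torus in the direction of $e$.

After separating the infinitely near points, $Y_F\smallsetminus B_F$ is obtained from its torus by attaching the same charts $xy=\prod_a(w-w_a)$. There the attaching circles have directions $\bar n_e$ and the cocores are the curves $E_{e,a}$. The quarter turn $\bar M\simeq N_F$ takes $\bar n_e$ to the direction of $e$, so it identifies the two handle decompositions. The handle decomposition shows that $H_2(S_F)/\ZZ\gamma=B_F^\perp$, and that $\beta$ is represented by $\sum\nu_{e,a}(\beta)\delta_{e,a}$ plus a chain in the central piece.

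We orient the discs so that $\delta_{e,a}\cdot E_{e,a}=1$, and so that a positive turn of $w_{e,a}$ about the origin acts by
\begin{equation}\label{eq:turn}
E_{e,a}\mapsto E_{e,a}+\gamma,\qquad \delta_{e,a}\mapsto\delta_{e,a}-\gamma.
\end{equation}
The cores for $G$ are then the cocores for $F$, which gives (a). By (a), the numbers $\nu_{e,a}(\beta)$ are determined by the image of $\beta$ in $\Lambda$, so $B_F^\perp\to\Lambda$ is injective. The class $E_{e,a}-E_{e,b}$ is the sphere over a path joining the two roots, and $\Omega$ tends to $\pm(2\pi i)^{-2}\frac{dx}{x}\wedge\frac{dw}{w}$. This gives (b). For (d), the restriction of $\beta$ to $S_F$ is a combination of cocores, and by \eqref{eq:turn} the loop sends $\beta$ to $\beta+(\mu\cdot\beta)\gamma$.

For (c), let $\lambda\cdot\beta$ be the winding number of $z^\beta$ as $\epsi$ turns once. This makes sense as a rational number by Lemma~\ref{lem:finite}. For $\beta$ in the positive cone we have $|z^\beta|<1$, so $z^\beta$ is $\epsi^{\lambda\cdot\beta}$ times a unit, after a finite base change. This gives the asymptotic formula. The volume of a central piece grows like $\log^2|\epsi|$, so $\lambda^2>0$.

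To compute $\lambda$, trivialise the central piece using the circle action of a vertex $v$ of $F$. In this trivialisation the roots on $e$ turn $-n_e(v)$ times. Hence $\lambda\cdot\beta=\sum n_e(v)\nu_{e,a}(\beta)$ for $\beta\in B_F^\perp$. This sum is unchanged if $v$ is replaced by an interior point of $F$. So it is zero on exceptional curves and positive on $0$-mutable curves. The claim about $\omega$ follows because the walls of $(-2)$-classes are locally finite in the positive cone.
\end{proof}

From now on $W_F$ also acts on $\Lambda$, by the same reflections.

\begin{lemma}\label{lem:supported}
Let $h$ be a diffeomorphism of $S$ which is the identity outside $S_F$. If $h$ preserves the positive cone and acts on $\Lambda$ with finite order, then it acts as an element of $W_F$.
\end{lemma}

\begin{proof}
Extend $h|_{S_F}$ by the identity to $Y_F$. On both $\Lambda$ and $\Pic Y_F$ the action is $x\mapsto x+\mathrm{var}(x|_{B_F^\perp})$, with the same variation map $\mathrm{var}\colon(B_F^\perp)^\vee\to B_F^\perp$. Both lattices are nondegenerate and contain $B_F^\perp$, so either action determines the other. In particular $h$ has finite order on $\Pic Y_F$.

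If $B_F^\perp$ is negative definite, then $h$ fixes a class of positive square supported on $B_F$. Otherwise $B_F^\perp$ contains a nonzero class of nonnegative square, which $h$ keeps in the same half of the cone. So $h$ preserves the positive cone of $Y_F$, and Lemma~\ref{lem:weyl} applies.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

\begin{lemma}\label{lem:codim}
Let $X'\subset\PP^n$ be an anticanonically embedded smooth Fano threefold. The hyperplane sections which do not have Du Val singularities form a set of codimension at least $3$.
\end{lemma}

\begin{proof}
The conormal variety $\mathcal C$ is smooth of dimension $n-1$. At $(x,H)$, the kernel of the differential of $\mathcal C\to\check\PP^n$ is the kernel of the Hessian of $H\cap X'$ at $x$. By Sard's theorem, the sections with a point of corank at least $2$ form a set of dimension at most $n-3$. Isolated points of corank at most $1$ have type $A$.

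Suppose that an $(n-2)$-dimensional family of the remaining sections is singular along curves. Its preimage is then all of $\mathcal C$, so by reflexivity the general singular curve is a line. The Hessian is a nondegenerate form on the normal bundle of this line with values in $\cO(1)$, so the normal bundle has degree $1$. But adjunction gives degree $-1$.
\end{proof}

\begin{proposition}\label{prop:necessary}
If $X$ is smoothable, then the facets of $P$ have $0$-mutable decompositions satisfying \eqref{eq:main}.
\end{proposition}

\begin{proof}
\emph{Step 1: the family.} The surfaces $\{s_0=\epsi\sum_Fc_Fs_F\}\subset X$ form a standard family over the torus $|c_F|=1$, with $g=(c_F+c_Gw^{k_e})^{\ell_e}$ at $\epsi=0$. Fix a small $\epsi$. Label the roots on each edge in opposite orders from the two sides. Then the exceptional curves of $e$ on $Y_F$ and on $Y_G$ have the same classes in $\Lambda$. Let $W_0$ be the finite group generated by the reflections in all exceptional curves; it permutes the labellings.

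Let $\Delta_F$ be the disc $|c_F|\le1$, with all other coordinates equal to $1$. For adjacent $F$ and $G$ we have the bidisc $\BB=\Delta_F\times\Delta_G$. Its boundary is the union of the solid tori $\Sigma_F=\{|c_G|=1\}$ and $\Sigma_G=\{|c_F|=1\}$.

The bundle $-K_X$ is very ample and its sections extend to the smoothing. Replace $X$ by a very close smooth fibre, and add a very small general section to the equations. By Lemma~\ref{lem:codim}, all surfaces over the bidiscs now have Du Val singularities. The discriminant misses the circles $\partial\Delta_F$ and meets each torus $\Sigma_F\cap\Sigma_G$ in a finite set. Over these tori the periods are close to the unperturbed ones, up to $W_0$. The class $\gamma$ is invariant over $\BB$, since it is represented near a third fixed point.

\emph{Step 2: monodromy.} Over $\Sigma_F$, every singular point lies in $S_F$ or near one of the original singular points of type $A$ on another edge. By Lemma~\ref{lem:supported}, the reflection in each vanishing cycle lies in $W_F$ or in $W_0$. Loops in the torus act through $W_0$. So the monodromy on $\Lambda$ over $\Sigma_F$ lies in $\langle W_F,W_0\rangle$. By the Lefschetz theorem \cite[Part~II]{GM}, the fundamental group of the complement of the discriminant in $\BB$ is generated by loops in $\partial\BB$.

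We can therefore choose a finite set $\{\alpha_i\}_{i\in I}$ of classes of internal curves, including all exceptional ones, whose reflections $\sigma_i$ generate a group $W$ containing the monodromy over every bidisc. Let $I_F\subset I$ index the $0$-mutable curves of $F$. We choose $I$ large enough that the monodromy over $\Sigma_F$ lies in the subgroup $W^F$ generated by $W_0$ and the $\sigma_i$ with $i\in I_F$.

By Proposition~\ref{prop:topology}(a), $\alpha_i\cdot\alpha_j\ge0$ for $i\ne j$. By (c), some point of the positive cone is positive on every $\alpha_i$. So $W$ is a Coxeter group, and $\{x\cdot\alpha_i\ge0\ \text{for all } i\}$ is a fundamental chamber in the positive cone \cite{Vi}.

\emph{Step 3: multiplicities.} Let $\tilde\BB\to\BB$ be the ramified Galois cover with group $W$ defined by the monodromy; it may be disconnected. By simultaneous resolution, $z$ is holomorphic on $\tilde\BB$. The stabiliser of a point is generated by reflections in roots $\alpha$ such that $z^\alpha=1$ at that point.

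Let $W$ act on $\Lambda\oplus\bigoplus_i\ZZ\varpi_i$ by $\sigma_j\varpi_i=\varpi_i+\delta_{ij}\alpha_i$. The cocycle $\sigma\mapsto z^{\sigma\varpi_i-\varpi_i}$ linearises the trivial line bundle on $\tilde\BB$. The reflection in $\alpha$ moves $\varpi_i$ by a multiple of $\alpha$, so stabilisers act trivially on the fibres. The bundle therefore descends to $\BB$, where it is trivial. Thus there are nowhere vanishing holomorphic functions $q_i=z^{\varpi_i}$ on $\tilde\BB$ which extend $z$ equivariantly. They are unique up to units on $\BB$.

Let $\phi_i$ be the maximum of $\log|q_i|$ on the fibres of $\tilde\BB\to\BB$. Since $\sigma\varpi_i-\varpi_i$ is a nonnegative combination of the $\alpha_j$, the maximum is attained where $\omega$ takes its value $\omega^+$ in the fundamental chamber. So $\phi_i$ is continuous and plurisubharmonic. The stabiliser of $\omega^+$ is generated by simple reflections, so $\phi_i$ is pluriharmonic outside the set
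\[
Z_i=\{\omega^+\cdot\alpha_i=0\}\subset\BB.
\]

Suppose that $\alpha_i$ is not exceptional. Near the torus, the markings of Proposition~\ref{prop:topology} form one $W_0$-orbit of sheets, and by (c) one of them has $\omega=\omega^+$. On these sheets $q_i$ is a single-valued function, and $\phi_i=\log|q_i|$. For $i\in I_F$, let $d_i$ be the winding number of $q_i$ along $\partial\Delta_F$. It depends only on the family over $\Delta_F$. It is the mass of $dd^c\phi_i$ on $\Delta_F$, so it is a nonnegative integer.

If $i\notin I_F$, then $W^F$ fixes $\varpi_i$. So $q_i$ extends from the torus to a unit near $\Sigma_F$, and it has winding number zero along $\partial\Delta_F$. We have $\phi_i\ge\log|q_i|$ there, with equality near the torus. By the maximum principle equality holds throughout, and
\begin{equation}\label{eq:vertical}
dd^c\phi_i=0\quad\text{near }\Sigma_F\qquad(i\notin I_F).
\end{equation}

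\emph{Step 4: the decompositions.} Let $\mu_F\in B_F^\perp\otimes\QQ$ be the class with $\nu_{e,a}(\mu_F)=1/k_e$ for all $e$ and $a$. It is orthogonal to all exceptional curves. Along $\partial\Delta_F$, the roots on an edge $e$ of $F$ make $1/k_e$ of a turn. Apply Proposition~\ref{prop:topology}(d) to an iterate of this loop. For $W_0$-invariant $\beta$, we find that $z^\beta$ has winding number $\mu_F\cdot\beta$.

The vector $\beta-\sum_i(\beta\cdot\alpha_i)\varpi_i$ is $W$-invariant. It defines a unit on $\BB$, which has winding number zero. Hence $\mu_F\cdot\beta=\sum_{i\in I_F}d_i\,\alpha_i\cdot\beta$. Taking $\beta$ to be a multiple of $\mu_G$ and using (a), we get
\[
\ell_e=\sum_{i\in I_F}d_i\sum_a\nu_{e,a}(\alpha_i)\qquad(e=F\cap G).
\]
So the curves $\alpha_i$ with $i\in I_F$, repeated $d_i$ times, form a $0$-mutable decomposition of $F$.

\emph{Step 5: the inequality.} Let $i\in I_F$ and $j\in I_G$, with $d_i,d_j>0$. By \eqref{eq:vertical}, the closed currents $dd^c\phi_i$ and $dd^c\phi_j$ define classes in $H^2(\BB,\Sigma_G)$ and $H^2(\BB,\Sigma_F)$. These are $d_i$ and $d_j$ times the generators. Their cup product in $H^4(\BB,\partial\BB)$ is nonzero, so their supports meet.

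At a point of $Z_i\cap Z_j$, the distinct classes $\alpha_i$ and $\alpha_j$ are orthogonal to $\omega^+$, which has positive square. Hence $(\alpha_i+\alpha_j)^2<0$, that is, $\alpha_i\cdot\alpha_j\le1$. By (a) and our choice of labels, this is \eqref{eq:main} when $k_e=1$.
\end{proof}

\section{Construction of smoothings}\label{sec:construction}

In this section we fix decompositions satisfying \eqref{eq:main}. We attach a number $t_C\in\CC$ to each member $C$ of each list, treating repeated curves separately. For an edge $e$ of $F$ put $\kappa_{e,i}=\sum_C\sum_{a\le i}\nu_{e,a}(C)$, where $C$ runs over the list of $F$. The same number for the other facet $G$ is written $\kappa'_{e,i}$.

\begin{definition}
A polynomial $g(u,w)$ is \emph{adapted to $F$} along $e$ if
\begin{equation}\label{eq:adapted}
g=\sum_{i\ge0}p_i(u)\,w^i\prod_C(u-t_C)^{\sum_{a>i}\nu_{e,a}(C)},\qquad p_0=1,\quad \deg p_i<\kappa_{e,i}\ \ (i\ge1),
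\end{equation}
and if, as $u\to t_C$, the roots of $g(u,\cdot)$ vanish to orders $\nu_{e,1}(C),\nu_{e,2}(C),\dots$. It is \emph{adapted to both sides} if moreover $w^{r_e}g(uw^{-k_e},w^{-1})$ is adapted to $G$.
\end{definition}

\begin{lemma}\label{lem:edge}
There are distinct nonzero numbers $t_C$ and reduced polynomials $g_e$, adapted to both sides, such that each $g_e(0,w)$ has simple roots. Moreover, if $1\le n\le\ell_e$ and $i+i'=k_en$, then
\begin{equation}\label{eq:cover}
\bigl(i\ge1\text{ and }n\le\kappa_{e,i}\bigr)\qquad\text{or}\qquad\bigl(i'\ge1\text{ and }n\le\kappa'_{e,i'}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We drop $e$ from the notation. Let $\nu=\sum_C\nu(C)$ and $\nu'=\sum_{C'}\nu(C')$. These are partitions of $\ell$, say with $p$ and $q$ nonzero parts. Let $h$ be the piecewise linear function on $[0,\ell]$ with $h(\kappa_i)=i$ for $0\le i\le p$, and define $h'$ likewise. They are convex, so $h(n)\le np/\ell$ and $h'(n)\le nq/\ell$. Condition \eqref{eq:cover} says that $\lceil h(n)\rceil+\lceil h'(n)\rceil\le kn+1$.

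Suppose first that $p+q\le k\ell$; this is automatic for $k\ge2$. Then $h(n)+h'(n)\le kn$, which gives \eqref{eq:cover}. Consider polynomials $u^\ell+\sum c_{n,i}u^{\ell-n}w^i$, with $1\le n\le\ell$ and $0\le i\le kn$. Formula \eqref{eq:adapted}, on both sides, imposes linear equations on the $c_{n,i}$ which depend continuously on the $t_C$.

When all $t_C=0$, the equations say that $c_{n,i}=0$ unless $h(n)\le i\le kn-h'(n)$. They are independent by \eqref{eq:cover}, so every solution deforms when the $t_C$ move slightly. The general solution has $p_i(0)\ne0$ for $i\le p$, and likewise on the other side. It is not divisible by $u$, and it is reduced by Bertini's theorem. Its deformations have $p_i(t_C)\ne0$ for $i\le p$, so their Newton polygons give the required orders of the roots.

Now suppose that $k=1$ and $p+q>\ell$. We may assume $p\ge q$. Put $m=\ell-p$, so $m<p$, and choose $C_1$ with $\nu_p(C_1)>0$. Applying \eqref{eq:main} to $C_1$ gives $\sum_{a>m}\nu_a(C')\le1$ for every $C'$. Hence $q=m+1$, and some number $r\ge1$ of the curves $C'$ have $\nu_{m+1}(C')=1$. From $r(m+1)\le\ell$ and $m<p$ we get $r\le p-m$. The last $p-m$ parts of $\nu$ equal $1$, and they come from $C_1$.

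Delete the last $r$ parts of $\nu(C_1)$, and the last part of each of these $r$ partitions $\nu(C')$. We are left with total size $\ell-r$, and with $p-r$ and $m$ parts. So the first case applies and gives a polynomial $g_0$. Put
\[
g=g_0\prod_{C'}(u-t_{C_1}-t_{C'}w),
\]
the product being over the $r$ chosen curves. For small general $t_C$ this is reduced and adapted to both sides. For $n\le\ell-r$, condition \eqref{eq:cover} follows from the first case. For $n>\ell-r$ we have $\lceil h(n)\rceil+\lceil h'(n)\rceil=(p-\ell+n)+q=n+1$.

Finally choose a small general $c_F$ for each facet, and substitute $u+c_F+c_Gw^{k}$ for $u$ on every edge. This translates the $t_C$ and preserves the properties above. By Bertini's theorem it makes the roots of $g(0,w)$ simple.
\end{proof}

We now construct the local families. Fix $F$. Let $C_1,\dots,C_r$ be the distinct curves in its list, with multiplicities $d_j$ and Newton polygons $F_j$. Let $p\in\bar M$ be primitive. We write $\tilde p\in M$ for its lift with minimum $0$ on $F$, and $\ell_p(Q)$ for the length of the face of a polygon $Q$ on which $p$ is minimal. Let $v_p\in N_F$ be the primitive vector which is zero on $p$ and positive on its clockwise side. For $p=\bar n_e$ we use the subscript $e$ in place of $p$.

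\begin{proposition}\label{prop:local}
For every $R\ge\max_e r_e$ there are series
\[
G_p\in\CC[\xi_1,\dots,\xi_r,w^{\pm1}][[\xi_{e,i}:1\le i\le R]],
\]
compatible with setting $\xi_{e,R}=0$, which have the following properties.
\begin{enumerate}
\item[(i)] $G_p\equiv\prod_j\xi_j^{\ell_p(F_j)}$ modulo the ideal $(\xi_{e,i})$. Modulo any power of this ideal, almost all $G_p$ equal $1$.
\item[(ii)] The anticlockwise product of the substitutions $\theta_p\colon\chi^m\mapsto\chi^mG_p(\chi^p)^{\langle m,v_p\rangle}$, where $m\in\bar M$, is the identity.
\item[(iii)] $G_p$ is homogeneous of degree $\ell_p(F)m_F$ for the grading in which $\deg\xi_j=d_jm_F$, $\deg\xi_{e,i}=\kappa_{e,i}m_F-in_e$ and $\deg w=\tilde p$.
\item[(iv)] Modulo the $\xi_{e',i}$ with $e'\ne e$, we have $G_e=\sum_{i\ge0}\xi_{e,i}w^i\prod_j\xi_j^{\sum_{a>i}\nu_{e,a}(C_j)}$, where $\xi_{e,0}=1$.
\end{enumerate}
\end{proposition}

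\begin{proof}
Define $Y$ as in Setup~\ref{setup}, but with $R$ blow-ups for each edge. We work in the ring $\mathcal R=\CC[q_1^{\pm1},\dots,q_r^{\pm1}][[b_{e,a}]]$, and we put
\[
\zeta^\beta=\prod_jq_j^{\beta\cdot C_j}\prod_{e,a}b_{e,a}^{\beta\cdot E_{e,a}}.
\]
Below, products over $a$ are present only when $p=\bar n_e$. Consider the scattering diagram with incoming functions $\prod_a(1+\zeta^{-E_{e,a}}w)$, and let $f_p$ be the outgoing functions of its consistent completion. By \cite{GPS} and \cite[Theorem~3.25]{GHK1},
\[
f_p^{\mathrm{can}}:=f_p\prod_a(1+\zeta^{E_{e,a}}w^{-1})=\exp\sum_\beta k_\beta N_\beta\,\zeta^\beta w^{-k_\beta}.
\]
Here $N_\beta$ is the Gromov--Witten count of rational curves of class $\beta$ which meet the boundary once, on the divisor of $p$, with multiplicity $k_\beta$. The $N_\beta$ are deformation invariant \cite[Lemma~3.9]{GHK1}. Reflections in internal curves are monodromy transformations \cite[Lemma~2.12]{GHK2}, so they preserve the $N_\beta$. Set
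\[
G_p=\prod_jq_j^{\ell_p(F_j)}\cdot f_p\prod_a(1+\zeta^{-E_{e,a}}w).
\]
The first factor is the change of monomial coordinates between adjacent cones, so consistency of the diagram is (ii). Note that $G_p=f_p^{\mathrm{can}}$ for $p\ne\bar n_e$, and $G_e=w^Rb_{e,1}\cdots b_{e,R}\,f_e^{\mathrm{can}}$.

It remains to introduce the $\xi$'s. Let $\alpha_i$ run over the $C_j$ and the exceptional curves. To $C_j$ attach the monomial $q_j$, and to $E_{e,i}-E_{e,i+1}$ attach $q_{e,i}=b_{e,1}\cdots b_{e,i}$. Together with the $q_{e,R}$ these form a basis of the monomials. Let $\sigma_i$ multiply $q_i$ by $\zeta^{\alpha_i}$ and fix the other basis elements. Then $\sigma_i$ acts on the $\zeta^\beta$ as the reflection in $\alpha_i$. Hence the coefficient of each power of $w$ in $G_p$ is invariant under the group generated by the $\sigma_i$.

Let $\xi_j$ and $\xi_{e,i}$ be the sums over the orbits of $q_j$ and $q_{e,i}$. The action on exponents is the standard action of a Coxeter group on weights. So each member of such an orbit is reached by steps which multiply by positive powers of the $\zeta^{\alpha_i}$. A step for an exceptional curve permutes the exponents of the $b_{e,a}$. A step for $C_j$ raises the degree in the $b$'s on at least two edges. Thus the orbit sums lie in $\mathcal R$, and they are compatible with lowering $R$.

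Every invariant element of $\mathcal R$ is a series in the $\xi$'s. Indeed, among its monomials of lowest degree in the $b$'s, take one whose $b$-exponents are lexicographically largest. Invariance forces its exponents in the basis above to be nonnegative. Subtract the corresponding product of $\xi$'s and continue. This process converges, and it expresses $G_p$ as required.

Property (i) is clear. For (iii), give $q_j$ degree $d_jm_F$ and $\zeta^{-E_{e,a}}$ degree $-n_e$. Then all the $\zeta^{\alpha_i}$ and all wall functions have degree zero. For (iv), set $b_{e',a}=0$ for $e'\ne e$. Then $f_e=1$ and $\xi_j=q_j$, and $\xi_{e,i}$ is $\prod_jq_j^{\sum_{a\le i}\nu_{e,a}(C_j)}$ times the $i$th elementary symmetric function of the $\zeta^{-E_{e,a}}$.
\end{proof}

Substitute $\xi_j=\prod(u-\epsi t_C)$, the product being over the $d_j$ copies of $C_j$. For the $\xi_{e,i}$ substitute any elements of $\epsi\,\CC[u][[\epsi]]$ which tend $\epsi$-adically to zero as $i\to\infty$. Then $\{xy=G_e\}$ is a formal deformation of $U_e$. It contains the trivial deformations of the charts $U_v$ of the two ends of $e$, with transition function $\theta_e$. The $\theta_p$ with $p$ inside the normal cone of $v$ are automorphisms of the trivial deformation of $U_v$, and we use their product to glue. Property (ii) is the cocycle condition.

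We obtain a formal deformation of $U_F\smallsetminus x_F$, with a function $u$ lifting $u_F$. Since $U_F$ has depth $3$ at $x_F$, it extends uniquely to $U_F$. The equation $u=0$ deforms $D\cap U_F$.

\begin{proposition}\label{prop:glue}
The $\xi_{e,i}\in(u,\epsi)^{\kappa_{e,i}}$ can be chosen so that these deformations glue to a formal deformation of $(X,D)$, and
\begin{equation}\label{eq:leading}
G_e\equiv\epsi^{\ell_e}g_e(u/\epsi,w)\pmod{(u,\epsi)^{\ell_e+1}}.
\end{equation}
\end{proposition}

\begin{proof}
Start with $\xi_{e,i}=\epsi^{\kappa_{e,i}}p_i(u/\epsi)$, where the $p_i$ are those of $g_e$ in \eqref{eq:adapted}. Evaluate the degrees in (iii) at an interior point $v$ of $e$. We find that a monomial of $G_e$ has order at least $\ell_e+\sum in_{e'}(v)$ in $(u,\epsi)$, the sum being over its factors $\xi_{e',i}$. Since $n_{e'}(v)>0$ for $e'\ne e$, property (iv) gives \eqref{eq:leading}.

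Suppose that the gluing has been done modulo $\epsi^m$. On $U_e$ we have two liftings modulo $\epsi^{m+1}$, namely $xy=G$ and $xy=G'$, coming from the two facets and written in the same coordinates. Both satisfy \eqref{eq:leading}. Their difference is a class in the space of first order deformations of the pair $(U_e,D)$, which is $\CC[u,w^{\pm1}]/(u^{\ell_e})$. We claim that it involves only monomials $u^{\ell_e-n}w^i$ with $n<m$.

Lift the given isomorphism to an automorphism $\varphi$ of the ambient space which is the identity modulo $\epsi$ and preserves the ideal $(u)$. Then
\[
\varphi(xy-G')\equiv(1+\epsi b)(xy-G)+\epsi^m\delta\pmod{\epsi^{m+1}},
\]
and the class is $\pm\delta|_{x=y=0}$. Modulo $(u,\epsi)^{\ell_e+1}$ this becomes $\varphi(x)\varphi(y)=(1+\epsi b)xy+\epsi^m\delta$. The left side has a critical point in $(x,y)$ with critical value zero. The critical value of the right side is $\epsi^m\delta|_{x=y=0}$. So this element lies in $(u,\epsi)^{\ell_e+1}$, which proves the claim.

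Let $i\ge1$ and $n\le\kappa_{e,i}$. By (iv), adding $\epsi^mu^{\kappa_{e,i}-n}$ to $\xi_{e,i}$ changes the class on $e$ by $\pm u^{\ell_e-n}w^i$. By (iii), it changes the classes on the other edges of $F$ only by monomials with smaller $n$. By \eqref{eq:cover}, each monomial can be removed in this way from one side or the other. So we can kill all the classes, by descending induction on $n$. Since $n<m$, the corrections lie in $(u,\epsi)^{\kappa_{e,i}+1}$, and \eqref{eq:leading} is preserved.

The liftings are now isomorphic on all overlaps, since the pairs on the smaller charts are rigid. The remaining obstruction lies in $H^2(X,T_X(-\log D))=H^2(X,\cO_X)^{\oplus3}=0$.
\end{proof}

\begin{lemma}\label{lem:vertex}
Pull back the deformation of $U_F$ to the blow-up of the origin in the $(u,\epsi)$-plane. Take a point of the exceptional curve at which $u/\epsi$ is different from all the $t_C$ of $F$. Choose local coordinates $(\pi,c)$ there, with $\pi=0$ the exceptional curve. Then, formally at $x_F$, the pull-back is isomorphic over $\CC[[\pi,c]]$ to the family $\{u_F=\pi\}\subset U_F$.
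\end{lemma}

\begin{proof}
Let $\cO$ be the completed local ring of $U_F\times\mathbb A^1_c$ at $(x_F,0)$, with $\pi=u_F$. Now $\xi_j$ is $\pi^{d_j}$ times a unit, and $\xi_{e,i}$ is divisible by $\pi^{\kappa_{e,i}}$. Put $w=\chi^{\tilde p}$ in $G_p$. By (iii), a monomial with factors $\xi_{e,i}$ becomes a multiple of $\pi^{\ell_p(F)}\prod w_e^{\,i}$. So $G_p/\pi^{\ell_p(F)}$ is a unit of $\cO$, and these units tend to $1$.

Each $\theta_p$ is therefore the toric transition function composed with an automorphism of $\cO$ which multiplies monomials by units. The ordered products of these automorphisms converge, and by (ii) they identify our gluing data with the toric gluing data. Functions on the punctured spectrum of $\cO/\pi^n$ extend, so we obtain a homomorphism from the completed local ring of the pull-back to $\cO$. It is an isomorphism modulo $\pi$, hence an isomorphism by flatness.
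\end{proof}

The formal deformation of Proposition~\ref{prop:glue} is projective, because $D$ is ample. By Artin approximation \cite{Ar} in the Hilbert scheme, there is a family $(X_\epsi,D_\epsi)$ over a disc which agrees with it to any prescribed order. Since $u_F$ is smooth away from its zero fibre, the conclusion of Lemma~\ref{lem:vertex} depends only on the family modulo a fixed power of $\pi$ \cite{El}. So we may assume that it holds for $X_\epsi$, with analytic isomorphisms.

\begin{proposition}\label{prop:terminal}
For small $\epsi\ne0$, the threefold $X_\epsi$ has terminal Gorenstein singularities.
\end{proposition}

\begin{proof}
Let $s_0$ now define $D_\epsi$, extend the section $s_F$, and put $S_{\epsi,c}=\{s_0=\epsi cs_F\}$. Near $x_G$ this surface is $u=\epsi h$, where $h(x_G)$ equals $c$ if $G=F$ and $0$ otherwise. In the chart of Lemma~\ref{lem:vertex} it is a graph over $U_G$. So (S1) holds, except at $x_F$ when $c$ is one of the $t_C$. By \eqref{eq:leading} and the Morse lemma, the local equation in (S2) holds with polynomial $g_e(c,w)$ on the edges of $F$, and $g_e(0,w)$ on the other edges. In particular $D_\epsi$ is smooth. As it is ample, $X_\epsi$ has isolated singularities.

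It remains to show that every singular point $x$ of $X_\epsi$ is compound Du Val. Away from the fixed points $X$ has only $cA$ singularities, and so does $X_\epsi$. So suppose that $x$ is near $x_F$. Fix a small $\eta>0$ and take $\epsi\ll\eta$. By Lemma~\ref{lem:vertex}, $x$ lies on a surface $S_{\epsi,c}$ with $c$ inside one of the discs $\Delta=\{|c-t_C|\le\eta\}$. It is enough to prove that all surfaces over $\Delta$ have Du Val singularities.

Over $\partial\Delta$ the family is standard, with simple roots. Since $g_e$ is adapted, we can label the roots so that $|w_{e,a}|$ has order $\eta^{\nu_{e,a}(C)}$ and $w_{e,a}$ winds $\nu_{e,a}(C)$ times, on average over an iterate of the loop. Outside $S_F$ the family is smoothly trivial over all of $\Delta$. By Lemmas~\ref{lem:finite} and~\ref{lem:supported}, the monodromy on $\Lambda$ lies in $W_F$.

Put $\beta=2\lambda+(\lambda\cdot C)C$. Then $\beta\cdot C=0$, $\beta^2>0$, and $\beta$ is nonnegative on every internal curve of $Y_F$. Consider
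\[
\psi(c)=\min_{\sigma\in W_F}\beta\cdot\sigma\omega(c).
\]
This is a single-valued positive superharmonic function outside the finite set of singular fibres, so it extends to a superharmonic function on $\Delta$.

Near $\partial\Delta$, parts (b) and (c) of Proposition~\ref{prop:topology} show that $\omega$ is brought into the fundamental chamber of $W_F$ by permuting roots with equal $\nu_{e,a}(C)$. Such permutations fix $\beta$. Hence $\psi=-\log|z^\beta|$ there. By (d), $z^\beta$ has winding number $C\cdot\beta=0$. So the Laplacian of $\psi$ has total mass zero, and $\psi$ is harmonic and bounded.

On the other hand $\psi^2\ge\beta^2\omega^2$. The period over $\gamma$ of a generator of the relative dualising sheaf is bounded, because $\gamma$ is represented outside $S_F$. So the volumes $\int\Omega\wedge\bar\Omega$ of this generator are bounded on the smooth fibres. By Fatou's lemma the volume is finite on the singular fibres too. A reduced Gorenstein surface with this property has Du Val singularities.
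\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:necessary}. Conversely, by Proposition~\ref{prop:terminal}, $X$ deforms to a Fano threefold with terminal Gorenstein singularities. Such a threefold is smoothable \cite{Na}. Hence $X$ lies in the closure of the locus of smooth threefolds in its Hilbert scheme.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:triangle}]
The only $0$-mutable decomposition of $G$ consists of the curve $(1+x)^{n+1}+y=0$, whose multiplicities along $e$ are $(1,\dots,1)$. So \eqref{eq:main} says that $\sum_a\nu_{e,a}(C)\le1$ for every curve $C$ in the decomposition of $F$.
\end{proof}

\begin{remark}
Let $P$ be the convex hull of $(\pm1,-1,-1)$, $(0,1,-1)$, $(0,-1,0)$ and $(0,0,1)$. It is reflexive, and four of its six facets give smooth charts. The other two meet along an edge of length $2$ and colength $1$. One is an $A_1$-triangle. The other is indecomposable and gives the singularity $\frac14(1,1,2)$, which is smoothable because it is a hyperplane section of the cone over the Veronese threefold. Thus every chart of $X_P$ is smoothable, and the criterion of \cite{Pe} does not apply. By Corollary~\ref{cor:triangle}, $X_P$ is not smoothable.
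\end{remark}

\begin{thebibliography}{99}

\bibitem{Ar} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem{CKPT} T.~Coates, A.~Kasprzyk, G.~Pitton, K.~Tveiten, \emph{Maximally mutable Laurent polynomials}, Proc. R. Soc. A 477 (2021).

\bibitem{CFP} A.~Corti, M.~Filip, A.~Petracci, \emph{Mirror symmetry and smoothing Gorenstein toric affine 3-folds}, Facets of Algebraic Geometry I, Cambridge Univ. Press, 2022.

\bibitem{CHP} A.~Corti, P.~Hacking, A.~Petracci, \emph{Smoothing Gorenstein toric Fano 3-folds}, arXiv:2412.06500.

\bibitem{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup\'er. 6 (1973).

\bibitem{EF} P.~Engel, R.~Friedman, \emph{Smoothings and rational double point adjacencies for cusp singularities}, J. Differential Geom. 118 (2021).

\bibitem{Fi} M.~Filip, \emph{Laurent polynomials and deformations of non-isolated Gorenstein toric singularities}, arXiv:2504.04486.

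\bibitem{Fr} R.~Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem{FM} R.~Friedman, J.~Morgan, \emph{On the diffeomorphism types of certain algebraic surfaces I}, J. Differential Geom. 27 (1988).

\bibitem{GM} M.~Goresky, R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GHK1} M.~Gross, P.~Hacking, S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem{GHK2} M.~Gross, P.~Hacking, S.~Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015).

\bibitem{GPS} M.~Gross, R.~Pandharipande, B.~Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem{HK} P.~Hacking, A.~Keating, \emph{Symplectomorphisms of some Weinstein 4-manifolds}, arXiv:2112.06797.

\bibitem{KS} M.~Kreuzer, H.~Skarke, \emph{Classification of reflexive polyhedra in three dimensions}, Adv. Theor. Math. Phys. 2 (1998).

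\bibitem{Lo} E.~Looijenga, \emph{Invariant theory for generalized root systems}, Invent. Math. 61 (1980).

\bibitem{Na} Y.~Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. 6 (1997).

\bibitem{NP} N.~Nekrasov, V.~Pestun, \emph{Seiberg--Witten geometry of four-dimensional $\mathcal N=2$ quiver gauge theories}, arXiv:1211.2240.

\bibitem{Pe} A.~Petracci, \emph{Some examples of non-smoothable Gorenstein Fano toric threefolds}, Math. Z. 295 (2020); arXiv:1804.07960.

\bibitem{Sy} M.~Symington, \emph{Four dimensions from two in symplectic topology}, Proc. Sympos. Pure Math. 71, Amer. Math. Soc., 2003.

\bibitem{Vi} E.~Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR-Izv. 5 (1971).

\end{thebibliography}

\end{document}
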